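\documentclass[12pt]{amsproc}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,dsfont,hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\one}{\mathds{1}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{propo}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{rem}[theo]{Remark}
\newtheorem{ass}{Assumption}
\numberwithin{equation}{section}

\begin{document}

\title{Exact sampling of the $\Phi^4_2$ Gibbs distribution in expected polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Singular stochastic partial differential equations, invariant distributions, exact simulation, Euclidean field theory, importance sampling}
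\subjclass{60H35;65C05;60H17;81T08}

\begin{abstract}
We consider the $P(\Phi)_2$ measure, which is the invariant Gibbs distribution of a renormalized parabolic stochastic PDE driven by space-time white noise on the two-dimensional torus. We construct an algorithm which writes, one after the other, the Fourier coefficients of a random field whose law is exactly this continuum measure. There is no bias from a time step, a mesh, a frequency cutoff or a burn-in period. After an initial stage, all coefficients with frequency at most $N$ are obtained in $O(N^2\log N)$ operations, in expectation and in any prescribed moment. This is optimal up to the logarithm. For quartic polynomials, which include the case of the stochastic Allen--Cahn equation, the cost of the initial stage is polynomial in the coefficients and in the side length of the torus. No convexity or weak coupling condition is needed, so the critical and low temperature regimes are covered. The main tool is an unbiased estimator, with values in $[\frac12,\frac32]$, of the contribution of the infinitely many modes which have not been simulated.
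\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Sampling the invariant distribution is one of the main reasons to discretize a parabolic stochastic partial differential equation (SPDE). This article deals with the equation
\begin{equation}\label{eq:SPDE}
dX(t)=-\Lambda X(t)\,dt\;-:\!P'(X(t))\!:dt+\sqrt2\,dW(t)
\end{equation}
on the torus $\T^2$. Here $\Lambda=1-\Delta$, $W$ is a cylindrical Wiener process, $P$ is a polynomial of even degree with positive leading coefficient, and the colons denote Wick renormalization. The solutions are distributions and not functions. The invariant law~\cite{DPD,TW} is the Gibbs distribution
\begin{equation}\label{eq:Gibbs}
d\mu_\star=Z^{-1}e^{-V}d\nu,\qquad V=\int_{\T^2}:\!P(\phi(x))\!:dx,
\end{equation}
where $\nu$ is the Gaussian free field, with covariance $\Lambda^{-1}$. It is the $P(\Phi)_2$ measure of Euclidean field theory, called $\Phi^4_2$ when $P$ is quartic.

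For the analogous problem on an interval, Br\'ehier~\cite[Theorem~4.4]{B} showed that a modified Euler scheme with step size $\tau$ has an invariant distribution at total variation distance $O(\tau^{1/2-\delta})$ from $\mu_\star$. He also removed the time-step bias by a Metropolis--Hastings correction. Three restrictions remain in that work. White noise is admissible in dimension one only. The drift must have a small Lipschitz constant, or the potential must be bounded in the Metropolis version. Finally, the states of the chain are infinite dimensional, and the spatial discretization needed to run it brings a bias back, see~\cite[Remark~4.5]{B}. We show that, for the purpose of sampling $\mu_\star$, the three restrictions can be lifted together, and that the error can be made equal to zero.

\subsection*{Contributions}

\subsubsection*{Main results}

We construct an algorithm which writes a sequence of real numbers distributed exactly as the Fourier coefficients of a field with law $\mu_\star$. A number is never revised once it has been written. Let $T_N$ be the number of operations needed to obtain the $(2N+1)^2$ coefficients with frequency at most $N$. For any prescribed $p$, Theorem~\ref{theo:general} gives
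\[
\bigl(\E[T_N^p]\bigr)^{1/p}\le A(P)+CN^2\log N,
\]
where $C$ depends only on $p$ and on the degree of $P$. The second term is the cost of one fast Fourier transform. Asymptotically, the interacting continuum field is thus as cheap to simulate as the free field on a grid.

For quartic $P$, Theorem~\ref{theo:quartic} shows that $A(P)$ is polynomial in the coefficients of $P$ and in the inverse of the leading one. It follows that $\Phi^4_2$ on a torus of side $L$ is sampled exactly in expected time polynomial in $L$ (Corollary~\ref{cor:volume}). This holds for all values of the parameters, including those for which the infinite volume model has several phases~\cite{GJS}.

\subsubsection*{The method}

Rejection sampling from $\nu$ meets two obstacles. First, renormalization makes $e^{-V}$ unbounded. Second, the Galerkin approximation $V_N$ of $V$ uses about $N^2$ coordinates and has a random error of size about $1/N$. Heuristically, a comparison of $e^{-V}$ with a uniform variable is then still undecided at level $N$ with probability $1/N$, which leads to an infinite expected cost.

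We never try to determine $V$. Instead we estimate
\[
r_K=\E\bigl[e^{-(V-V_K)}\,\big|\,\text{modes with frequency at most }K\bigr].
\]
The exponential is expanded to a fixed order around each cutoff, and the expansions around two consecutive cutoffs are subtracted. After a conditional expectation, all terms up to that order cancel. The remainder is smaller than any chosen power of $1/N$, and the exponent of its cost does not depend on that power. This smallness holds only outside rare events, whereas exact sampling needs deterministic bounds. We obtain them by simulating the rare events with explicit Gaussian changes of measure. The result is an unbiased estimator of $r_K$ with values in $[\frac12,\frac32]$, which can be used in an acceptance probability. It reduces the continuum problem to one finite dimensional problem. For quartic $P$, the latter is reduced in turn to a ferromagnetic Ising model of polynomial size.

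\subsection*{Comparison with the literature}

In dimension one, Gibbs distributions with respect to a Brownian bridge can be sampled exactly by the methods of Beskos, Papaspiliopoulos and Roberts~\cite{BR,BPR}. These evaluate the potential along the path at Poisson points, which has no meaning for a distribution-valued field. For finite dimensional diffusions, Blanchet and Zhang~\cite{BZ} gave a general exact sampler with infinite expected cost, and Blanchet, Jin and Liu~\cite{BJL} have recently obtained finite expected cost. Rejection sampling driven by unbiased estimators is also the basis of~\cite{CCDR}. For targets on function spaces, Agapiou, Roberts and Vollmer~\cite{ARV} construct unbiased estimators of expectations, but not samples.

For $\Phi^4_2$, convergence rates are known for Galerkin approximations of~\eqref{eq:SPDE}, see~\cite{MZ}. Bauerschmidt and Dagallier~\cite{BD} proved a logarithmic Sobolev inequality which is uniform in the lattice spacing, and also in the volume when the susceptibility is bounded. Samplers based on such results are approximate. We are not aware of an earlier exact sampler with finite expected cost for an interacting continuum $P(\Phi)_2$ measure, even at weak coupling on the unit torus.

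Several ingredients are classical. The balance between the logarithmic lower bound on $V_N$ and the probability of large fluctuations is Nelson's argument~\cite{N}. Finite order expansions of conditional partition functions, scale by scale, appear in~\cite{Ben}. Random truncation of a telescoping series is due to McLeish~\cite{McL} and Rhee and Glynn~\cite{RG}, and Jacob and Thiery~\cite{JT} showed that such estimators cannot be made nonnegative by a generic procedure. Our proposals are defensive mixtures~\cite{H} of exponential tilts, in the spirit of~\cite{ABL}. The approximation of a quartic spin by a block of Ising spins is due to Simon and Griffiths~\cite{SG}. For the Ising model we use the results of Guo and Jerrum~\cite{GJ}, which build on~\cite{JS}, and of Propp and Wilson~\cite{PW}. The new part is the exact removal of the cutoff at finite cost.

\subsection*{Organization of the manuscript}

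Section~\ref{sec:setting} gives the setting and Section~\ref{sec:algo} describes the algorithm. The main results are stated in Section~\ref{sec:results}. Section~\ref{sec:aux} contains the auxiliary results and Section~\ref{sec:proofs} the proofs of the main ones. Section~\ref{sec:appli} presents two applications and the limits of the approach.

\section{Setting}\label{sec:setting}

\subsection{Notation and assumptions}\label{sec:notation}

Let $\T^2=\R^2/\Z^2$. On $\Z^2$ and on $\T^2$, $|\cdot|$ is the distance to $0$ for the maximum norm. A \emph{level} is a power of two, and sums over $J$, $K$ or $N$ run over levels. Set $B_N=\{\alpha\in\Z^2:|\alpha|\le N\}$, with the convention $B_0=\emptyset$. Let $\GG_M\subset\T^2$ be the uniform grid with $M^2$ points. For a trigonometric polynomial $u$ with frequencies in $B_N$, the average of $u$ over $\GG_M$ equals its integral if $M>N$. Bernstein's inequality gives
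\begin{equation}\label{eq:Bernstein}
\|u\|_\infty\le2\max_{\GG_M}|u|\qquad\text{if }M\ge16N.
\end{equation}

\begin{ass}\label{ass:P}
One has $P(u)=\sum_{j=1}^Da_ju^j$, where $D\ge2$ is even and $a_D>0$.
\end{ass}

The size of $P$ is measured by $\Theta=2+a_D^{-1}+\sum_j|a_j|$. An integer $p\ge1$ is fixed throughout. Constants $C,c\in(0,\infty)$ depend only on $D$ and $p$. We set
\[
\varepsilon=\frac1{20D^2},\qquad\eta=\frac{\varepsilon}{2D},\qquad s=21p,\qquad k=4Ds.
\]
In a statement about a level $N\ge2$, the notation $a\lesssim b$ means $a\le C\Theta^C(\log N)^Cb$. For fixed $\delta>0$, the relation $a\lesssim1$ implies $a\le N^\delta$ as soon as $N$ exceeds a constant times a power of $\Theta$. This is used finitely many times. We fix a level
\[
N_0\le C\Theta^C
\]
such that all the resulting inequalities hold for $N\ge N_0$.

\subsection{The Gibbs distribution and its Galerkin approximation}

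The functions $e_\alpha(x)=\cos(2\pi\alpha\cdot x)+\sin(2\pi\alpha\cdot x)$, $\alpha\in\Z^2$, form an orthonormal basis of eigenfunctions of $\Lambda$, with eigenvalues $\omega_\alpha=1+4\pi^2(\alpha_1^2+\alpha_2^2)$. Those indexed by $B_N$ are also orthonormal for the average over $\GG_M$ if $M>2N$. We identify a field $\phi=\sum_\alpha\omega_\alpha^{-1/2}\gamma_\alpha e_\alpha$ with its coordinates $\gamma=(\gamma_\alpha)$. Under $\nu$ these are independent standard Gaussian variables. The letter $\nu$ also denotes the law of any subfamily, and $\cF_N$ is the $\sigma$-field generated by $\gamma_{B_N}=(\gamma_\alpha)_{\alpha\in B_N}$. Conditional expectations given $\cF_N$ are taken under $\nu$.

For $v\in\R$, let $P(u;v)=e^{-v\partial_u^2/2}P(u)$ be the Wick ordered polynomial, and let $P^{(a)}(u;v)$ be its $a$-th derivative in $u$. For $v\ge0$ and $0\le a\le D$, one has
\begin{equation}\label{eq:Pbounds}
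|P^{(a)}(u;v)|\le C\Theta(1+|u|+\sqrt v)^{D-a},\qquad P(u;v)\ge-C\Theta^C(1+v)^C.
\end{equation}
With the monic Hermite polynomials $H_a$, one also has the addition formula
\begin{equation}\label{eq:addition}
P(u+\psi y;v+\psi^2)=\sum_{a=0}^D\frac1{a!}P^{(a)}(u;v)\,\psi^aH_a(y).
\end{equation}
Define
\begin{equation}\label{eq:Galerkin}
\phi_N=\sum_{\alpha\in B_N}\omega_\alpha^{-1/2}\gamma_\alpha e_\alpha,\qquad
v_N=\sum_{\alpha\in B_N}\omega_\alpha^{-1},\qquad
V_N=\int_{\T^2}P(\phi_N(x);v_N)\,dx.
\end{equation}
The variable $\phi_N(x)$ has variance $v_N\le C\log(2N)$, and $V_N$ is centered. It is computed exactly from $\gamma_{B_N}$ in $CN^2\log(2N)$ operations, by a fast Fourier transform on $\GG_{8DN}$. We use the following classical result of Nelson~\cite{N,S}, see~\cite{DPD} for the torus.

\begin{propo}\label{propo:Nelson}
The martingale $(V_N)$ converges to a limit $V$ in $L^r(\nu)$, and $e^{-V_N}$ converges to $e^{-V}$ in $L^r(\nu)$, for every $r\in[1,\infty)$.
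\end{propo}

This defines $\mu_\star$ in~\eqref{eq:Gibbs}. For any centered function $U$ of the coordinates which is bounded from below, we write $Z_U=\int e^{-U}d\nu$ and $d\mu_U=Z_U^{-1}e^{-U}d\nu$. Jensen's inequality gives $Z_U\ge1$.

\subsection{Lattice approximation}\label{sec:lattice}

Given a level $N$, let $M=2N^2+1$. The functions $e_\alpha$, $\alpha\in B_{N^2}$, diagonalize the finite difference version of $\Lambda$ on $\GG_M$. The eigenvalues are $\tilde\omega_\alpha=1+4M^2\sum_{i=1}^2\sin^2(\pi\alpha_i/M)$, and they satisfy
\begin{equation}\label{eq:eigen}
\omega_\alpha/3\le\tilde\omega_\alpha\le\omega_\alpha,\qquad\omega_\alpha-\tilde\omega_\alpha\le C|\alpha|^4M^{-2}.
\end{equation}
For $J\le N^2$, define $\tilde\phi_J$, $\tilde v_J$ and $\tilde V_J$ as in~\eqref{eq:Galerkin}, with $\tilde\omega_\alpha$ in place of $\omega_\alpha$ and the average over $\GG_M$ in place of the integral. Set $U_N=\tilde V_{N^2}$, which is centered. Under $\mu_{U_N}$, the vector $(\tilde\phi_{N^2}(x))_{x\in\GG_M}$ has a density proportional to
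\begin{equation}\label{eq:latticelaw}
\exp\Bigl(-\frac12\sum_{x\sim y}(u_x-u_y)^2-\sum_xw(u_x)\Bigr),\qquad w(u)=\frac1{M^2}\Bigl(\frac{u^2}2+P(u;\tilde v_{N^2})\Bigr),
\end{equation}
where the first sum runs over nearest neighbor edges. By~\eqref{eq:Pbounds},
\begin{equation}\label{eq:stability}
\min(V_N,V_{2N},U_N)\ge-N^\eta\qquad\text{for }N\ge N_0.
\end{equation}

\subsection{Model of computation}

We use the real-number model which is customary in exact simulation. Each of the following counts as one operation: an arithmetic operation, a comparison, a memory access, an evaluation of an elementary function or of the integer part, and a draw of a uniform or Gaussian variable. For convenience, an evaluation of the Green function $G$ of $\Lambda$ also counts as one operation. Remark~\ref{rem:Green} shows that this last convention can be dropped. The \emph{cost} of a routine is the $L^p$ norm of its number of operations, given its input.

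\section{Description of the algorithm}\label{sec:algo}

\subsection{Tame levels}

A level $N$ is called \emph{tame} for the configuration $\gamma$ if
\[
\sum_{J\le N}\max_{\GG_{8DJ}}|\phi_J-\phi_{J/2}|\le N^\eta,
\]
where $\phi_{1/2}=0$. This depends only on $\gamma_{B_N}$ and is tested in $CN^2\log(2N)$ operations. If $K\ge N_0$ is tame, then~\eqref{eq:Bernstein} and~\eqref{eq:Pbounds} give
\begin{equation}\label{eq:tame}
\|\phi_K\|_\infty\le2K^\eta\le K^\varepsilon,\qquad V_K\le K^\varepsilon.
\end{equation}
Let $\tau_0<\tau_1<\cdots$ be the tame levels which are at least $N_0$. They are stopping times. They are almost surely finite under $\nu$, hence under $\mu_\star$, by Lemma~\ref{lem:tame} below and the Borel--Cantelli lemma.

\subsection{The stages}\label{sec:stages}

Set $r_N=\E[e^{V_N-V}|\cF_N]$. The density of $\mu_\star$ on $\cF_N$ is $Z^{-1}e^{-V_N}r_N$. Under $\mu_\star$, the law of $(\tau_0,\gamma_{B_{\tau_0}})$ is therefore proportional to the measure
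\begin{equation}\label{eq:Pi0}
\Pi_0(N,d\gamma)=\tfrac23\,\one_{\{\tau_0=N\}}\,e^{-V_N}r_N\,\nu(d\gamma_{B_N}),\qquad N\ge N_0.
\end{equation}
Let $\tau^+$ be the first tame level larger than $K$. Given $\tau_i=K$ and $\gamma_{B_K}$, the law of $\tau_{i+1}$ and of the new coordinates is proportional to
\begin{equation}\label{eq:PiK}
\Pi_K(N,d\gamma)=\tfrac23\,\one_{\{\tau^+=N\}}\,e^{V_K-V_N}r_N\,\nu(d\gamma_{B_N\setminus B_K}),\qquad N\ge2K.
\end{equation}
The total mass of $\Pi_K$ is $\frac23r_K$.

The \emph{initial stage} of the algorithm samples the normalization of $\Pi_0$ and writes the coordinates obtained. Each \emph{later stage} starts from the current tame level $K$, samples the normalization of $\Pi_K$ and writes the new coordinates. Since $\tau_i\ge2^i$, the sequence written in this way has law $\mu_\star$. The problem is to carry out the stages, although $r_N$ is an integral over infinitely many coordinates.

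\subsection{Trials}

Let $\Pi$ be a measure with total mass $|\Pi|\le1$. A \emph{trial for $\Pi$} is a routine which either fails or returns a point, in such a way that a point of a set $A$ is returned with probability $\Pi(A)$. Independent trials, repeated until the first success, sample $\Pi/|\Pi|$. If one trial has cost $a$, then by Minkowski's inequality the total cost is at most
\begin{equation}\label{eq:loop}
a\sum_{i\ge0}(1-|\Pi|)^{i/p}\le\frac{pa}{|\Pi|}.
\end{equation}
Trials for constant multiples of $\Pi_0$ and $\Pi_K$ are constructed in Section~\ref{sec:proof-general}.

\section{Main results}\label{sec:results}

\begin{theo}\label{theo:general}
Fix $D$ and $p$. There is an algorithm which, given a polynomial $P$ satisfying Assumption~\ref{ass:P}, successively writes real numbers $(\gamma_\alpha)_{\alpha\in\Z^2}$ such that the field $\sum_\alpha\omega_\alpha^{-1/2}\gamma_\alpha e_\alpha$ has exactly the law $\mu_\star$. The number $T_N$ of operations performed until $\gamma_{B_N}$ has been written satisfies
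\begin{equation}\label{eq:cost}
\bigl(\E[T_N^p]\bigr)^{1/p}\le A(P)+CN^2\log N\qquad\text{for all }N\ge2,
\end{equation}
with $A(P)\le\exp(C\Theta^C)$.
\end{theo}

\begin{theo}\label{theo:quartic}
If $D=4$, then Theorem~\ref{theo:general} holds with $A(P)\le C\Theta^C$.
\end{theo}

No sign or smallness condition is imposed on $a_1,\dots,a_{D-1}$. Any algorithm has $T_N\ge(2N+1)^2$, so the dependence on $N$ is optimal up to the logarithm. Both theorems rest on the following result.

\begin{propo}\label{propo:key}
Let $K\ge N_0$ be a tame level. Given $\gamma_{B_K}$, one can generate at cost $CK^2$ a random variable $\hat r_K$ with values in $[\frac12,\frac32]$ and with mean $r_K$.
\end{propo}

The identity for the mean holds for $\nu$-almost every such $\gamma_{B_K}$. This suffices, because all configurations drawn by the algorithm have densities.

\section{Auxiliary results}\label{sec:aux}

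\subsection{Importance sampling of rare configurations}

A \emph{proposal of level $N$} is a probability density with respect to $\nu$, for finitely many coordinates, which can be sampled and evaluated in at most $CN^{20}$ operations. It may depend on other coordinates which are frozen. It is also viewed as a density for any larger set of coordinates.

The basic example is built from unit vectors $\xi_1,\dots,\xi_n$ and a number $S>0$:
\begin{equation}\label{eq:shift}
q(\gamma)=\frac1n\sum_{i=1}^ne^{S\,\xi_i\cdot\gamma-S^2/2},\qquad\text{so that}\quad q(\gamma)\ge\frac{e^{St/2}}n\quad\text{if }t=\max_i\xi_i\cdot\gamma\ge S.
\end{equation}
It is sampled by adding $S\xi_i$, with $i$ uniform, to a standard Gaussian vector.

\begin{lemma}\label{lem:tame}
Let $N\ge N_0$. Let $K=0$, or let $K<N$ be a tame level with $\gamma_{B_K}$ frozen. There is a proposal $q'_N$ of level $N$, for the coordinates in $B_N\setminus B_K$, such that $q'_N\ge\exp(N^{3\eta/2})$ whenever $N$ is not tame. In particular, $\nu(N\text{ is not tame})\le\exp(-N^{3\eta/2})$.
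\end{lemma}

\begin{proof}
If $N$ is not tame, the terms with $K<J\le N$ in the definition of tameness have a sum larger than $(1-2^{-\eta})N^\eta$. Hence $|\phi_J(x)-\phi_{J/2}(x)|\ge cN^\eta/\log N$ for one of these $J$ and some $x\in\GG_{8DJ}$. There are at most $CN^2$ such linear forms, and their variances are bounded by $C$. Apply~\eqref{eq:shift} to the normalized forms and their opposites, with $S=cN^\eta/\log N$ for a smaller $c$.
\end{proof}

The next lemma treats the increments of the potential. They are small because of cancellations, so a bound on the field does not control them. We consider two situations at once, both with $N\ge N_0$.
\begin{itemize}
\item[(G)] The level $K\in[N_0,N]$ is tame and $\gamma_{B_K}$ is frozen, $N'=2N$, $M=16DN$, and $(\tilde\omega,\tilde\phi,\tilde v,\tilde V)$ stands for $(\omega,\phi,v,V)$.
\item[(L)] $K=0$, $N'=N^2$, $M=2N^2+1$, and the tildes have the meaning of Section~\ref{sec:lattice}.
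\end{itemize}
Let $\Gamma=\max\{|\gamma_\alpha|:\alpha\in B_{N'}\setminus B_K\}$, and define the good event
\[
\cG_N=\Bigl\{\Gamma\le N^\varepsilon,\quad\max_{\GG_M}\max(|\tilde\phi_N|,|\tilde\phi_{N'}|)\le N^{2\varepsilon},\quad|\tilde V_{N'}-\tilde V_N|\le N^{-1/4}\Bigr\}.
\]

\begin{lemma}\label{lem:good}
In both situations there is a proposal $q_N$ of level $N$, for the coordinates in $B_{N'}\setminus B_K$, such that $q_N\ge\exp(N^{3\varepsilon/2}+\Gamma)$ outside $\cG_N$.
\end{lemma}

\begin{proof}
Let $S=N^\varepsilon$, and let $\langle\cdot\rangle$ be the average over $\GG_M$. In both situations $\tilde V_J=\langle P(\tilde\phi_J;\tilde v_J)\rangle$ for $J\le N'$. Enumerate $B_{N'}\setminus B_K$ as $\alpha(1),\alpha(2),\dots$ with $|\alpha(i)|$ nondecreasing. Write $\gamma_i,e_i,\tilde\omega_i$ accordingly, and $\psi_i=\tilde\omega_i^{-1/2}e_i$. The proposal is $q_N=(q^0+q^++q^-)/3$, with the three densities defined below.

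$\bullet$ \emph{Large linear forms.} For an interval $I$ of indices, set
\[
\zeta_I=\sum_{i\in I}\gamma_i\psi_i,\qquad\sigma_I^2=2\sum_{i\in I}\tilde\omega_i^{-1}.
\]
The variance of $\zeta_I(x)$ is at most $\sigma_I^2\lesssim1$. Consider the coordinates $\gamma_i$ and the nonzero forms $\zeta_I(x)$, $x\in\GG_M$, normalized and with both signs. There are at most $CN^{12}$ of them. Let $q^0$ be the associated density~\eqref{eq:shift}, let $t\ge\Gamma$ be the largest of these forms, and let $\cS=\{t\le S\}$. Outside $\cS$ one has
\[
q^0\ge cN^{-12}e^{St/2}\ge cN^{-12}\exp(S^2/4+\Gamma)\ge3\exp(N^{3\varepsilon/2}+\Gamma).
\]
It remains to consider $\cS\setminus\cG_N$.

$\bullet$ \emph{Martingale decomposition.} Set $\phi^{i}=\tilde\phi_K+\sum_{j\le i}\gamma_j\psi_j$ and $v^{i}=\tilde v_K+\sum_{j\le i}\psi_j^2$. On $\cS$ one has $\Gamma\le S$, and $|\zeta_I|\le S\sigma_I$ and $|\phi^i|\lesssim S$ on the grid. Thus only the third condition in $\cG_N$ can fail. By~\eqref{eq:addition},
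\begin{equation}\label{eq:mart}
\tilde V_{N'}-\tilde V_N=\sum_{i}\sum_{a=1}^Du_{i,a}H_a(\gamma_i),\qquad
u_{i,a}=\frac{\one_{\{|\alpha(i)|>N\}}}{a!}\bigl\langle P^{(a)}(\phi^{i-1};v^{i-1})\psi_i^a\bigr\rangle.
\end{equation}
The coefficient $u_{i,a}$ depends only on the coordinates before $\gamma_i$. On $\cS$, \eqref{eq:Pbounds} gives $|u_{i,a}|\lesssim S^D|\alpha(i)|^{-a}$, and therefore
\[
\sum_i\sum_{a\ge3}|u_{i,a}H_a(\gamma_i)|\lesssim S^{2D}N^{-1},\qquad\sum_iu_{i,2}^2\lesssim S^{2D}N^{-2}.
\]
For $a=1$ we use orthogonality. Divide the indices with $|\alpha(i)|>N$ into $\lesssim N$ intervals $I$ with $\sigma_I^2\le2/N$. Let $F_I$ be the function $P'(\phi^{i-1};v^{i-1})$ for the first index $i$ of $I$. On $\cS$, for all $i\in I$, one has $|P'(\phi^{i-1};v^{i-1})-F_I|\lesssim S^DN^{-1/2}$ on the grid. Bessel's inequality then yields
\[
\sum_{i\in I}u_{i,1}^2\lesssim N^{-2}\sum_{i\in I}\langle F_Ie_i\rangle^2+\sigma_I^2S^{2D}N^{-1}\lesssim S^{2D}N^{-2}.
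\]
We sum over $I$ and use $S^{2D}\le N^{1/20}$. For $N\ge N_0$, this shows that on $\cS$
\begin{equation}\label{eq:QV}
\sum_i(u_{i,1}^2+u_{i,2}^2)\le N^{-3/4},\qquad\sum_i\sum_{a\ge3}|u_{i,a}H_a(\gamma_i)|\le\tfrac12N^{-1/4}.
\end{equation}

$\bullet$ \emph{Tilting the martingale.} Set $d_i=u_{i,1}\gamma_i+u_{i,2}(\gamma_i^2-1)$ if $\sum_{j\le i}(u_{j,1}^2+u_{j,2}^2)\le N^{-3/4}$, and $d_i=0$ otherwise. With $\theta=N^{3/8}/4$, define
\[
q^\pm=\prod_i\frac{e^{\pm\theta d_i}}{\E[e^{\pm\theta d_i}\,|\,\gamma_1,\dots,\gamma_{i-1}]}.
\]
For a standard Gaussian variable $y$, $b_1\in\R$ and $|b_2|\le\frac14$, one has
\[
\E\bigl[e^{b_1y+b_2(y^2-1)}\bigr]=\frac{e^{-b_2}}{\sqrt{1-2b_2}}\exp\Bigl(\frac{b_1^2}{2(1-2b_2)}\Bigr)\le e^{2(b_1^2+b_2^2)},
\]
and the tilted law is Gaussian. Thus $q^\pm$ is explicit, it is sampled by drawing Gaussian variables one after the other, and $q^\pm\ge\exp(\pm\theta\sum_id_i-1)$. On $\cS\setminus\cG_N$, \eqref{eq:mart} and~\eqref{eq:QV} give $|\sum_id_i|\ge\frac12N^{-1/4}$. Since $\Gamma\le N^\varepsilon$ there,
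\[
\max(q^+,q^-)\ge\exp(N^{1/8}/8-1)\ge3\exp(N^{3\varepsilon/2}+\Gamma).
\]

There are at most $CN^4$ coordinates and grid points. Sampling or evaluating $q_N$ therefore takes at most $CN^{16}$ operations.
\end{proof}

Situation (L) is used only in Section~\ref{sec:proof-quartic}. Until then, $\cG_N$, $\Gamma$ and $q_N$ refer to (G).

\begin{lemma}\label{lem:mixture}
Let $K\ge N_0$ be a tame level with $\gamma_{B_K}$ frozen, and let $N\ge K$. There is a proposal $Q_N\ge\frac12$ of level $N$, for the coordinates in $B_{2N}\setminus B_K$, such that
\begin{align}
e^{2(V_K-V_N)}&\le16\,Q_N&&\text{everywhere},\label{eq:Q1}\\
Q_N&\ge N^{-1}\exp(N^{3\varepsilon/2}+\Gamma)&&\text{outside }\cG_N.\label{eq:Q2}
\end{align}
\end{lemma}

\begin{proof}
Let $Q_N$ be the mixture which gives weight $1/J$ to $q_J$ for each level $J\in[K,N]$, and the remaining weight to the constant density $1$. That remaining weight is at least $\frac12$, and~\eqref{eq:Q2} follows from Lemma~\ref{lem:good}.

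Note that $\sum_{J\ge N_0}J^{-1/4}\le1$. If $\cG_J$ holds for all $J\in[K,N)$, then $|V_K-V_N|\le1$, and~\eqref{eq:Q1} follows from $e^2\le8$. Otherwise let $J$ be the largest level in $[K,N)$ for which $\cG_J$ fails. Then $|V_N-V_{2J}|\le1$, so~\eqref{eq:stability} and~\eqref{eq:tame} give $V_K-V_N\le K^\varepsilon+J^\eta+1\le3J^\varepsilon$. On the other hand, $Q_N\ge J^{-1}\exp(J^{3\varepsilon/2})\ge\exp(6J^\varepsilon)$.
\end{proof}

\subsection{Conditional moments of the remainder}

Set $m_{N,n}=\E[(V_N-V)^n|\cF_N]/n!$.

\begin{lemma}\label{lem:moments}
Let $0\le n\le k$. Given $\gamma_{B_N}$, one can generate in $CN^2$ operations a random variable $\hat m_{N,n}$ with mean $m_{N,n}$, such that $\hat m_{N,0}=1$ and
\[
|\hat m_{N,n}|\le\Bigl(C\Theta\,(1+\|\phi_N\|_\infty+\sqrt{v_N})^D\,N^{-\frac1{2D}}\Bigr)^n.
\]
\end{lemma}

\begin{proof}
The covariance of $\phi-\phi_N$ is
\[
G_{>N}(x)=G(x)-\sum_{\alpha\in B_N}\frac{e^{2\pi\mathrm i\alpha\cdot x}}{\omega_\alpha}=\sum_{J\ge N}g_J(x),\qquad g_J(x)=\sum_{J<|\alpha|\le2J}\frac{e^{2\pi\mathrm i\alpha\cdot x}}{\omega_\alpha}.
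\]
One has $|g_J|\le C$. Along each of the $4J+1$ lines of $B_{2J}$ parallel to a coordinate axis, the coefficients of $g_J$ have total variation at most $CJ^{-2}$. Summation by parts in the direction of the largest component of $x$ gives $|g_J(x)|\le C(J|x|)^{-1}$. Hence $|g_J(x)|\le C(J|x|)^{-1/D}$, and
\begin{equation}\label{eq:Green}
|G_{>N}(x)|\le\sum_{J\ge N}|g_J(x)|\le C(N|x|)^{-1/D}.
\end{equation}

Let $n\ge1$. The addition formula and Wick's theorem give $m_{N,n}=\int_{(\T^2)^n}F(x)\,dx$, with
\[
F(x)=\frac{(-1)^n}{n!}\sum_{l}\prod_{i=1}^nP^{(l_i)}(\phi_N(x_i);v_N)\prod_{i<j}\frac{G_{>N}(x_i-x_j)^{l_{ij}}}{l_{ij}!}.
\]
The sum runs over the symmetric matrices $l$ of nonnegative integers, with zero diagonal, whose row sums $l_i$ belong to $[1,D]$. To justify this formula, one first replaces $V$ by $V_J$, then lets $J\to\infty$ using Proposition~\ref{propo:Nelson} and the integrable bound below. Each $l$ satisfies $\sum_{i<j}l_{ij}\ge n/2$, and all distances are at most $1$. Thus~\eqref{eq:Green} implies
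\[
\prod_{i<j}|G_{>N}(x_i-x_j)|^{l_{ij}}\le CN^{-\frac n{2D}}\prod_{j=2}^n\max_{i<j}\frac1{|x_i-x_j|}.
\]
Draw $x_1$ uniformly. For $j\ge2$, choose $i<j$ uniformly, and draw $x_j-x_i$ with density $1/(4|z|)$. For the latter, draw $|z|$ uniformly in $(0,\frac12)$, then a uniform point on the boundary of the square with that radius. The joint density of the points is
\[
\rho(x)=\prod_{j=2}^n\frac1{4(j-1)}\sum_{i<j}\frac1{|x_i-x_j|}.
\]
By~\eqref{eq:Pbounds}, $\hat m_{N,n}=F(x)/\rho(x)$ has the required properties. It needs a bounded number of values of $\phi_N$ and $G_{>N}$.
\end{proof}

\begin{rem}\label{rem:Green}
Exact values of $G$ are not needed. The function $G$ is the periodization of the radial function $K_0/(2\pi)$, where $K_0$ is the modified Bessel function. Truncating the sum over periods and the series of $K_0$ gives $G^{(j)}$, with $|G^{(j)}-G|\le2^{-j}$, in a number of operations polynomial in $j$. Let $2^{j_0}=N$, and draw $j\ge j_0$ with probability $2^{j_0-j-1}$. Then $G^{(j_0)}+2^{j-j_0+1}(G^{(j+1)}-G^{(j)})$ has mean $G$ and is within $4/N$ of $G$. Using an independent copy in each factor $G_{>N}$ preserves~\eqref{eq:Green}, the mean of $\hat m_{N,n}$ and the cost $CN^2$.
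\end{rem}

\subsection{Combining trials when a normalization constant is unknown}

\begin{lemma}\label{lem:combine}
Let $U$ be a centered function of finitely many coordinates, with $U\ge-t$ for some $t>0$. Assume that one has a sampler for $\mu_U$, a trial for $\Pi'/Z_U$ and a trial for $e^t\Pi''$. Then, without knowing $Z_U$, one obtains a trial for $b(\Pi'+\Pi'')/Z_U$, for some $b\in[\frac14,\frac12]$. It uses at most one call to each of these routines, one draw from $\nu$ and one evaluation of $U$.
\end{lemma}

\begin{proof}
Toss a fair coin. In the first case, draw $\gamma'$ from $\nu$, and run the trial for $\Pi'/Z_U$ if $U(\gamma')\le t$. In the second case, draw $\gamma'$ from $\mu_U$, and run the trial for $e^t\Pi''$ with probability $\one_{\{U(\gamma')\le t\}}e^{U(\gamma')-t}$. The mean of this probability is $e^{-t}\nu(U\le t)/Z_U$. If no trial is run, the routine fails. The claim holds with $b=\nu(U\le t)/2$, and Markov's inequality applied to $U+t$ gives $b\ge\frac14$.
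\end{proof}

\subsection{Sampling the quartic lattice model}

We rely on the following known result.

\begin{propo}[\cite{GJ,PW}]\label{propo:Ising}
Let $\beta\in(0,1]$, and consider a simple graph with $n$ vertices. The distribution on $\{-1,1\}^n$ proportional to $\exp(\beta\sum_{i\sim j}\sigma_i\sigma_j)$ can be sampled exactly at cost $C(n+\beta^{-1})^C$.
\end{propo}

Indeed, Guo and Jerrum bound the relaxation time of the single-edge dynamics of the associated random cluster model by a polynomial in $n$. The heat-bath version has comparable rates and is monotone. Its coupling time therefore has exponential tails on a polynomial scale, and coupling from the past applies~\cite{PW}. One then gives independent signs to the clusters.

\begin{lemma}\label{lem:lattice}
If $D=4$, then $\mu_{U_N}$ can be sampled exactly at cost $C(\Theta N)^C$.
\end{lemma}

\begin{proof}
It suffices to sample~\eqref{eq:latticelaw}, since $\gamma$ is then recovered by a discrete Fourier transform. A common translation and a common sign change of the $u_x$ preserve the gradient term. We may thus assume that $w(u)=gu^4+bu^2-hu$ with $g>0$ and $h\ge0$. The numbers $g$, $1/g$, $|b|$, $h$ and $M$ are bounded by $\Xi=C(\Theta N)^C$.

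$\bullet$ \emph{A dominating density.} Let $\ell\le C\Xi^C$ be a sufficiently large integer and $\vartheta=(12g/\ell)^{1/4}\le1$. Set
\[
E(u)=\ell\Bigl(\log\cosh(\vartheta u)-\frac{(\vartheta u)^2}2+\frac{(\vartheta u)^4}{12}\Bigr),\qquad
\bar w(u)=w(u)-E(u)=\frac\kappa2u^2-hu-\ell\log\cosh(\vartheta u),
\]
where $\kappa=2b+\sqrt{12g\ell}\ge1$. For $y\ge0$ one has $0\le\tanh y-y+y^3/3\le2y^5/15$. By integration,
\[
0\le E(u)\le\ell(\vartheta u)^6/45\le C\Xi^{3/2}\ell^{-1/2}u^6.
\]
We draw $u$ from the density~\eqref{eq:latticelaw} with $\bar w$ in place of $w$, and accept it with probability $\exp(-\sum_xE(u_x))$. An accepted vector has the required law.

To bound the acceptance probability, use $y(y-\tanh y)\ge c\min(y^4,y^2)$. For large $\ell$, this gives
\[
u\bar w'(u)\ge2bu^2-hu+c\min\bigl(gu^4,\sqrt{g\ell}\,u^2\bigr)\ge u^2-C\Xi^3.
\]
Write the dominating density as $e^{-H}$. Integration by parts gives $\E[u\cdot\nabla H(u)]=M^2$, and the gradient term contributes a nonnegative amount to $u\cdot\nabla H(u)$. Hence $\E[\sum_xu_x^2]\le C\Xi^5$. With probability at least $\frac12$, one then has $\sum_xE(u_x)\le C\Xi^{17}\ell^{-1/2}\le1$. The acceptance probability is at least $1/(2e)$.

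$\bullet$ \emph{Ising representation.} Attach $\ell$ spins with values $\pm1$ to each site $x$, and let $\Sigma_x$ be their sum. Let $\mathcal A=(\kappa+4)I-\mathcal J$, where $\mathcal J$ is the adjacency matrix of $\GG_M$. The dominating density is the $u$-marginal of the law proportional to
\[
\exp\bigl(-\tfrac12u\cdot\mathcal Au+u\cdot(h+\vartheta\Sigma)\bigr).
\]
Given the spins, $u$ is an explicit Gaussian vector. The spin marginal is proportional to $\exp(\frac12(h+\vartheta\Sigma)\cdot\mathcal A^{-1}(h+\vartheta\Sigma))$. The matrix $\mathcal A^{-1}=\sum_{j\ge0}(\kappa+4)^{-j-1}\mathcal J^j$ has nonnegative entries and row sums $1/\kappa$. This marginal is therefore a ferromagnetic Ising model with a nonnegative external field. Represent the field by couplings to one additional spin, and multiply all spins by that one at the end. We obtain a model without field, with $n=\ell M^2+1$ spins and couplings $J_{ij}\in[0,\Xi]$.

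$\bullet$ \emph{Reduction to equal couplings.} Let $J'_{ij}=n^{-2}\lfloor n^2J_{ij}\rfloor$. Sample the model with couplings $J'$, and accept with probability $\exp(\sum_{i<j}(J_{ij}-J'_{ij})(\sigma_i\sigma_j-1))\ge e^{-1}$. To sample that model, join $i$ and $j$ by $n^2J'_{ij}$ paths of length two, each with a new middle vertex. Apply Proposition~\ref{propo:Ising} to this graph, with $\cosh(2\beta)=e^{2/n^2}$. Summing over a middle spin produces the coupling $n^{-2}$ between its two neighbors. The size of the graph and $1/\beta$ are bounded by $C\Xi^C$, and~\eqref{eq:loop} concludes the proof.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Proof of Proposition~\ref{propo:key}}

\begin{proof}
$\bullet$ \emph{A telescoping series.} Set
\[
A_N=e^{-V_N}\sum_{n=0}^km_{N,n},\qquad\delta_N=V_N-V_{2N},\qquad R_j(y)=e^y-\sum_{i=0}^j\frac{y^i}{i!}.
\]
By Proposition~\ref{propo:Nelson}, $A_N$ converges to $e^{-V}$ in $L^1(\nu)$. Since $V_N-V=\delta_N+(V_{2N}-V)$, the binomial formula and the tower property give
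\[
\sum_{n=0}^km_{N,n}=\E\Bigl[\sum_{n=0}^km_{2N,n}\sum_{i=0}^{k-n}\frac{\delta_N^i}{i!}\,\Big|\,\cF_N\Bigr].
\]
On the other hand, $A_{2N}=e^{-V_N}e^{\delta_N}\sum_nm_{2N,n}$. We subtract, sum over the levels $N\ge K$ and condition on $\cF_K$. This yields
\begin{equation}\label{eq:series}
r_K=\sum_{n=0}^km_{K,n}+\sum_{N\ge K}\E\Bigl[e^{V_K-V_N}\sum_{n=0}^km_{2N,n}R_{k-n}(\delta_N)\,\Big|\,\cF_K\Bigr],
\end{equation}
with convergence in $\nu$-probability.

$\bullet$ \emph{A deterministic bound for each term.} Freeze $\gamma_{B_K}$, with $K$ tame. For $N\ge K$, draw the coordinates in $B_{2N}\setminus B_K$ from $Q_N$. Then generate the variables of Lemma~\ref{lem:moments}, and set
\[
Y_N=\frac{e^{V_K-V_N}}{Q_N}\sum_{n=0}^k\hat m_{2N,n}R_{k-n}(\delta_N).
\]
The mean of $Y_N$ is the term of index $N$ in~\eqref{eq:series}. We claim that, for every outcome,
\begin{equation}\label{eq:YN}
|Y_N|\le\tfrac14N^{-s}.
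\end{equation}

Assume first that $\cG_N$ holds. Then $\|\phi_{2N}\|_\infty\le2N^{2\varepsilon}$ by~\eqref{eq:Bernstein}. Since $2\varepsilon D=\frac1{10D}$, Lemma~\ref{lem:moments} gives $|\hat m_{2N,n}|\le N^{-n/(4D)}$. Moreover $|R_j(\delta_N)|\le2|\delta_N|^{j+1}\le2N^{-(j+1)/(4D)}$. Finally, \eqref{eq:Q1} and $Q_N\ge\frac12$ give $e^{V_K-V_N}\le6Q_N$. Recalling that $k=4Ds$, we get
\[
|Y_N|\le12(k+1)N^{-\frac{k+1}{4D}}\le\tfrac14N^{-s}.
\]

Assume now that $\cG_N$ fails. The norms $\|\phi_N\|_\infty$ and $\|\phi_{2N}\|_\infty$ are at most $CN(1+\Gamma)$. Hence $|\delta_N|\lesssim(N(1+\Gamma))^D$ and $|\hat m_{2N,n}|\lesssim(N(1+\Gamma))^{Dn}$. By~\eqref{eq:stability} and~\eqref{eq:tame},
\[
e^{V_K-V_N}|R_j(\delta_N)|\le e^{V_K-V_{2N}}+e^{V_K-V_N}(1+|\delta_N|)^j\le2e^{2N^\varepsilon}(1+|\delta_N|)^j.
\]
Since $(1+\Gamma)^{Dk}\le Ce^\Gamma$, it follows that $Q_N|Y_N|\le\exp(3N^\varepsilon+\Gamma)$. Then~\eqref{eq:Q2} gives $|Y_N|\le N\exp(3N^\varepsilon-N^{3\varepsilon/2})$, which proves~\eqref{eq:YN}. In particular, the series~\eqref{eq:series} converges absolutely when $K$ is tame, and the identity holds almost everywhere on that event.

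$\bullet$ \emph{The estimator.} Select at most one level, each $N\ge K$ having probability $N^{-s}$. Set
\[
\hat r_K=\sum_{n=0}^k\hat m_{K,n}+N^sY_N,
\]
where the last term is omitted if no level is selected. By~\eqref{eq:series}, the mean of $\hat r_K$ is $r_K$. By~\eqref{eq:tame} and Lemma~\ref{lem:moments}, one has $\sum_{n=1}^k|\hat m_{K,n}|\le kK^{-1/(4D)}\le\frac14$. With~\eqref{eq:YN}, this gives $|\hat r_K-1|\le\frac12$. Since $s=21p$, the cost is at most $CK^2+C\sum_{N\ge K}N^{-s/p}N^{20}\le CK^2$.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:general}}\label{sec:proof-general}

\begin{proof}
Below, to \emph{submit} a configuration at a tame level $N$ means to discard its coordinates outside $B_N$, to generate $\hat r_N$ with fresh randomness, and to return $(N,\gamma_{B_N})$ with probability $\frac23\hat r_N$. By Proposition~\ref{propo:key}, the configuration is returned with probability $\frac23r_N\ge\frac13$. A trial fails whenever nothing is returned.

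$\bullet$ \emph{Later stages.} Let $K\ge N_0$ be tame, with $\gamma_{B_K}$ frozen. For $N\ge2K$, define events $\mathcal R_N$ and proposals $Q'_N$ by
\begin{align*}
\mathcal R_{2K}&=\{\tau^+=2K\}\setminus\cG_K,&Q'_{2K}&=q_K,\\
\mathcal R_N&=\{\tau^+=N\},&Q'_N&=\tfrac12(Q_N+q'_{N/2})\qquad\text{for }N>2K.
\end{align*}
We claim that
\begin{equation}\label{eq:rare}
N^se^{V_K-V_N}\le Q'_N\qquad\text{on }\mathcal R_N.
\end{equation}
For $N=2K$, this follows from $V_K-V_{2K}\le2K^\varepsilon$ and Lemma~\ref{lem:good}. For $N>2K$, the level $N/2$ is not tame on $\mathcal R_N$. Then~\eqref{eq:Q1} and Lemma~\ref{lem:tame} give
\[
Q'_N\ge\sqrt{Q_Nq'_{N/2}}\ge\tfrac14e^{V_K-V_N}\exp\bigl(\tfrac12(N/2)^{3\eta/2}\bigr)\ge N^se^{V_K-V_N}.
\]

The trial follows at most one of the following branches.
\begin{itemize}
\item[(a)] With probability $\frac12$, draw the coordinates in $B_{2K}\setminus B_K$ from $\nu$. If $\cG_K$ holds and $2K$ is tame, submit the configuration at level $2K$ with probability $\frac13e^{V_K-V_{2K}}\le1$.
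\item[(b)] With probability $\frac16N^{-s}$ for each $N\ge2K$, draw the new coordinates from $Q'_N$. If $\mathcal R_N$ holds, submit the configuration at level $N$ with probability $N^se^{V_K-V_N}/Q'_N$, which is at most $1$ by~\eqref{eq:rare}.
\end{itemize}
Comparison with~\eqref{eq:PiK} shows that this is a trial for $\Pi_K/6$. It succeeds with probability $r_K/9\ge1/18$. Its cost is at most $CK^2\log K+C\sum_{N\ge2K}N^{-s/p}N^{20}$. By~\eqref{eq:loop}, the stage has cost at most $CK^2\log K$.

$\bullet$ \emph{Initial stage.} Let $U=V_{N_0}$ and $t=N_0^\eta$, and assume that $\mu_U$ can be sampled at cost $a$. Write $\Pi_0=\Pi'+\Pi''$, where $\Pi'$ is the part of~\eqref{eq:Pi0} with $N=N_0$.

A trial for $\Pi'/Z_U$ consists in drawing from $\mu_U$ and submitting the result if $N_0$ is tame. By~\eqref{eq:stability} and Lemma~\ref{lem:tame},
\[
\mu_U(N_0\text{ is not tame})\le\exp(N_0^\eta-N_0^{3\eta/2})\le\tfrac12,
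\]
so this trial succeeds with probability at least $\frac16$.

For a trial for $e^t\Pi''$, select each $N>N_0$ with probability $N^{-s}$, and draw $\gamma_{B_N}$ from the proposal $q'_{N/2}$ of Lemma~\ref{lem:tame} with $K=0$. If $\tau_0=N$, submit the configuration with probability $N^se^{t-V_N}/q'_{N/2}$. Since $N/2$ is then not tame, this number is at most $N^s\exp(2N^\eta-(N/2)^{3\eta/2})\le1$. The cost of this trial is at most $C$.

Lemma~\ref{lem:combine} gives a trial for a multiple of $\Pi_0$ which succeeds with probability at least $\frac1{24}$. By~\eqref{eq:loop}, the cost of the initial stage is at most
\begin{equation}\label{eq:initial}
A(P)=C\bigl(a+N_0^2\log N_0\bigr).
\end{equation}
In general, $\mu_U$ can be sampled by drawing from $\nu$ and accepting with probability $e^{-U-t}$. This succeeds with probability at least $e^{-t}$, so $A(P)\le\exp(C\Theta^C)$.

$\bullet$ \emph{Conclusion.} The output has law $\mu_\star$ by Section~\ref{sec:stages}. Writing $\gamma_{B_N}$ requires the initial stage and at most one later stage for each level $K<N$. Whether the stage at level $K$ is run is decided before it starts. Minkowski's inequality therefore gives $(\E[T_N^p])^{1/p}\le A(P)+C\sum_{K<N}K^2\log K$, which implies~\eqref{eq:cost}.
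\end{proof}

\subsection{Proof of Theorem~\ref{theo:quartic}}\label{sec:proof-quartic}

\begin{proof}
Write $N=N_0$. By~\eqref{eq:initial}, it suffices to sample $\mu_{V_N}$ at cost $C\Theta^C$. We work with the coordinates in $B_{N^2}$, in situation (L), and set $U=U_N$ and $t=N^\eta$.

By~\eqref{eq:eigen}, one has $|\tilde\omega_\alpha^{-1/2}-\omega_\alpha^{-1/2}|\le C|\alpha|N^{-4}$ and $|\tilde\omega_\alpha^{-1}-\omega_\alpha^{-1}|\le CN^{-4}$. On $\cG_N$, summing over $B_N$ gives
\[
\|\tilde\phi_N-\phi_N\|_\infty\le CN^{\varepsilon-1},\qquad|\tilde v_N-v_N|\le CN^{-2}.
\]
Since $M>DN$, both $V_N$ and $\tilde V_N$ are averages over $\GG_M$. Hence $|\tilde V_N-V_N|\lesssim N^{2\varepsilon D+\varepsilon-1}$ on $\cG_N$, by~\eqref{eq:Pbounds}. Together with $|U-\tilde V_N|\le N^{-1/4}$, this shows that $|U-V_N|\le1$ on $\cG_N$.

Let $\Pi'$ and $\Pi''$ be the restrictions of the measure $e^{-V_N-1}\nu$ to $\cG_N$ and to its complement. For a trial for $\Pi'/Z_U$, draw from $\mu_U$ using Lemma~\ref{lem:lattice}, and accept with probability $\one_{\cG_N}e^{U-V_N-1}$. By~\eqref{eq:stability} and Lemma~\ref{lem:good}, one has $\mu_U(\cG_N^c)\le\exp(N^\eta-N^{3\varepsilon/2})\le\frac12$. This trial thus succeeds with probability at least $e^{-2}/2$. For a trial for $e^t\Pi''$, draw from $q_N$, and accept with probability
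\[
\one_{\cG_N^c}\,e^{t-V_N-1}/q_N\le\exp(2N^\eta-N^{3\varepsilon/2})\le1.
\]
Lemma~\ref{lem:combine} and~\eqref{eq:loop} provide a sampler for the normalization of $\Pi'+\Pi''$, which is $\mu_{V_N}$. Its cost is at most $C(\Theta N_0)^C\le C\Theta^C$. The coordinates outside $B_N$ are then discarded.
\end{proof}

\section{Applications and limitations}\label{sec:appli}

\subsection{Large tori}

For $L\ge1$, let $\mu_\star^L$ be the measure~\eqref{eq:Gibbs} on $\R^2/L\Z^2$, where the free field and the Wick ordering are those of $1-\Delta$ on that torus.

\begin{cor}\label{cor:volume}
If $D=4$, then $\mu_\star^L$ can be sampled exactly in the sense of Theorem~\ref{theo:general}. The Fourier coefficients indexed by $B_N$ are obtained at cost $C(\Theta L)^C+CN^2\log N$.
\end{cor}

\begin{proof}
The map $\phi\mapsto\phi(L\,\cdot)$ sends the free field to the Gaussian field on $\T^2$ with covariance $(L^2-\Delta)^{-1}$. Its variance at level $N$ is $v_N-d_N$, where
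\[
d_N=\sum_{\alpha\in B_N}\Bigl(\frac1{\omega_\alpha}-\frac1{\omega_\alpha+L^2-1}\Bigr)
\]
increases to a limit $d\le C(1+\log L)$. The rescaled Galerkin approximation of $\mu_\star^L$ has a density with respect to $\nu$ proportional to
\[
\exp\Bigl(-\int_{\T^2}\bigl(L^2P(\phi_N;v_N-d_N)+\tfrac12(L^2-1)\phi_N^2\bigr)dx\Bigr).
\]
Letting $N\to\infty$, the rescaled measure is~\eqref{eq:Gibbs} for the quartic polynomial $L^2P(u;-d)+\frac12(L^2-1)u^2$, with its constant term removed. The size of this polynomial is at most $C\Theta L^3$, and Theorem~\ref{theo:quartic} applies.
\end{proof}

\subsection{Total variation error with a deterministic budget}

As in~\cite{B}, let $d_{\rm TV}$ be normalized so that singular distributions are at distance $2$.

\begin{cor}
Stop the algorithm after $n$ operations, and return $\gamma_{B_N}$ if it has been written and $0$ otherwise. Let $\rho_n$ be the law of the output, and let $\mu_{\star,N}$ be the law of $\gamma_{B_N}$ under $\mu_\star$. Then
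\[
d_{\rm TV}(\rho_n,\mu_{\star,N})\le2\Bigl(\frac{A(P)+CN^2\log N}{n}\Bigr)^p.
\]
\end{cor}

\begin{proof}
The output coincides with an exact sample on the event $\{T_N\le n\}$. Apply Markov's inequality and~\eqref{eq:cost}.
\end{proof}

Since $p$ is arbitrary, every polynomial order of convergence in total variation is attained for these marginals. The order is measured in terms of the total work, and includes the effect of the frequencies which are not simulated.

\subsection{Limitations}

The results are complexity statements. The constants and the exponent of $\Theta$ given by the proofs are very large, and we make no claim about practical efficiency. The polynomial bound on the initial stage uses the ferromagnetic structure of the quartic model, and is not proved for $D\ge6$. We do not treat the law of~\eqref{eq:SPDE} at a finite time. Finally, the argument does not extend as it stands to dimension three, where the lower bound~\eqref{eq:stability} fails.

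\end{document}
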